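\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Walks, word length, and commensurability]{Extremal walks, word length, and the commensurability of uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of group elements which can be reached at nearly maximal speed by walks on a Cayley graph of a lattice in a semisimple Lie group. It follows that, in any rank and for any finite generating set, word length in an irreducible lattice is not determined by the Cartan projection, even to first order.

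We combine this with Ratner's theorem to prove a rigidity theorem for uniform lattices acting on symmetric spaces with no hyperbolic plane factor. For each Cayley graph of such a lattice $\Gamma$ there is an $L>1$ such that any group having a Cayley graph quasi-isometric to it, with multiplicative distortion less than $L$, is virtually isomorphic to $\Gamma$. In particular, two such lattices with roughly isometric Cayley graphs are commensurable.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the following question:

\begin{quotation}
If two uniform lattices in a semisimple Lie group have Cayley graphs which look isometric from far away, must the lattices be commensurable?
\end{quotation}

The answer depends on what is meant by \emph{look isometric}. Quasi-isometry is too weak, because all uniform lattices in a given group are quasi-isometric. (For irreducible non-uniform lattices quasi-isometry does imply commensurability, by work of Schwartz, Farb and Eskin; see \cite{Schwartz,Eskin} and the survey \cite{Farb}.) At the other extreme one can ask for an actual isometry of graphs. This case belongs to the theory of lattice envelopes and graphical discreteness \cite{Furman1,MSSW}. In between lie the \emph{rough isometries}, which preserve distances up to a bounded error, and the \emph{asymptotic isometries}, which preserve them up to a sublinear error. We allow all of these, and even a small linear error.

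The closest earlier work concerns hyperbolic groups. Furman \cite{Furman2} and Fujiwara \cite{Fujiwara} compare invariant metrics up to a bounded error. Hao \cite{Hao} studies the group of rough isometries of a hyperbolic space, and proves a dichotomy in which one alternative is that the metric is roughly that of a rank one symmetric space. The case of rough isometries in rank one may well be accessible by those methods. We know of no earlier answer in higher rank, and of none which tolerates a linear error.

Our results are as follows.

Abels and Margulis \cite{AM} proved that a word metric on a reductive Lie group is, up to a bounded error, a norm of the Cartan projection. We show that for an irreducible lattice the corresponding statement always fails, and by a linear amount. For every finite generating set there are arbitrarily long pairs of elements whose Cartan projections are within distance $3$, but whose word lengths differ by a definite factor (Theorem \ref{lengththm}). In rank one this is essentially known: in the uniform case, for instance, stable word lengths lie in a discrete subgroup of $\mathbb R$, and lengths of closed geodesics do not. That argument depends on hyperbolicity.

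Next we answer the question above, for symmetric spaces having no factor $\mathbb H^2$. Every Cayley graph of a uniform lattice $\Gamma$ has a constant $L>1$ with the following property. If it is quasi-isometric, with distortion less than $L$, to any Cayley graph of any group $\Lambda$, then $\Lambda$ is virtually isomorphic to $\Gamma$ (Theorem \ref{mainthm}). The constant cannot be chosen independently of the generating set of $\Gamma$ (Example \ref{sharp}). The proof blows up the quasi-isometry at a point of differentiability, in the manner of Mostow and Schwartz (Section \ref{qi}), and then applies Ratner's theorem (Section \ref{comm}). We do not settle the case of products with a factor $\mathbb H^2$.

Both results rest on an estimate for walks of nearly maximal speed (Theorem \ref{walkthm}), to which Sections \ref{walks}--\ref{proof} are devoted. Its proof borrows two ideas. The first is that a Barabanov function \cite{Barabanov} forces a cross-ratio inequality between extremal matrix products. Bochi and Rams \cite{BochiRams}, following Bousch and Mairesse \cite{BM}, used this for dominated $2\times2$ cocycles. The second, due to Minty \cite{Minty} and to McCann, Pass and Warren \cite{MPW}, is that such an inequality confines a set to a Lipschitz graph. The version we need is proved in the Appendix.

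\section{Generalities on graphs and semisimple groups}
\label{general}

\begin{definition}
A quasi-isometry $f$ has \emph{distortion at most $L$} if there are $s>0$ and $C\geq0$ such that, for all $x,y$,
\[
s\,d(x,y)-C\leq d(fx,fy)\leq Ls\,d(x,y)+C.
\]
It has \emph{distortion less than $L$} if it has distortion at most $L'$ for some $L'<L$.
\end{definition}

\begin{example}
Call a quasi-isometry $f$ an \emph{asymptotic isometry} if $d(fx,fy)/d(x,y)\to1$ as $d(x,y)\to\infty$. Such a map has distortion less than $L$ for every $L>1$. Rough isometries are asymptotic isometries.
\end{example}

\begin{definition}
A \emph{$\Gamma$-graph} is a connected, locally finite graph on which the group $\Gamma$ acts with finite vertex stabilizers and finitely many orbits of vertices. It is \emph{free} if the stabilizers are trivial. We fix a vertex $x_*$ and write $|\gamma|=d(x_*,\gamma x_*)$.
\end{definition}

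A Cayley graph for a finite generating set is a free $\Gamma$-graph, and with $x_*=1$ the quantity $|\gamma|$ is word length.

\subsection{The Cartan projection}
Throughout, $X$ is a symmetric space of noncompact type with base point $o$, and $G$ is the identity component of its isometry group. Thus $G$ is a product of noncompact simple groups with trivial center. Let $G=KAN$ be an Iwasawa decomposition, where $K$ fixes $o$, and let $\aaa^+$ be the closed positive chamber in $\aaa=\operatorname{Lie}A$. Every $g\in G$ can be written as
\[
g=k\exp(\kappa(g))\,l,\qquad k,l\in K,\quad\kappa(g)\in\aaa^+.
\]
We give $\aaa$ the inner product for which $d_X(o,go)=\|\kappa(g)\|$. The Jordan projection is $\lambda(g)=\lim_n\kappa(g^n)/n$. The sum of the positive restricted roots, counted with their multiplicities $m_\alpha$, is denoted by $2\rho$.

\begin{fact}[See \cite{BQ,Helgason}]
\label{cartan}
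For all $g,h,h'\in G$,
\[
\|\kappa(hgh')-\kappa(g)\|\leq\|\kappa(h)\|+\|\kappa(h')\|.
\]
Haar measure on $G$ is the image of $dk\,J(a)\,da\,dl$ under $(k,a,l)\mapsto k\exp(a)l$, where
\[
J(a)=\prod_{\alpha>0}(\sinh\alpha(a))^{m_\alpha}\leq e^{2\rho(a)},\qquad a\in\aaa^+.
\]
\end{fact}

\begin{fact}[Abels--Margulis--Soifer \cite{AMS}, Benoist \cite{Benoist}]
\label{ams}
Let $\Gamma<G$ be Zariski dense. There are a finite set $\Phi\subset\Gamma$ and a constant $C$ such that for each $\gamma\in\Gamma$ some $\phi\in\Phi$ satisfies $\|\lambda(\gamma\phi)-\kappa(\gamma)\|\leq C$.
\end{fact}

This formulation can be found in \cite[Section 4]{GGKW}. It applies to lattices, by the Borel density theorem.

\section{Counting lattice points}
\label{counting}

We need only a lower bound, which is a standard consequence of mixing.

\begin{lemma}
\label{countlemma}
Let $\Gamma<G$ be an irreducible lattice. There is a $c_0>0$ such that for all $a\in\aaa^+$ of sufficiently large norm,
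\[
\#\{\gamma\in\Gamma:\|\kappa(\gamma)-a\|\leq3\}\geq c_0e^{2\rho(a)}.
\]
\end{lemma}

\begin{proof}
Put $D_a=\{g:\|\kappa(g)-a\|\leq1\}$. The set $\kappa(D_a)$ contains the translate by $a$ of a fixed closed ball in the interior of $\aaa^+$. So $\vol D_a\gg e^{2\rho(a)}$, by Fact \ref{cartan}.

Let $\varphi(\Gamma g)=\sum_\gamma1_{D_0}(\gamma g)$. By the Howe--Moore theorem \cite{HM}, the action of $G$ on $\Gamma\backslash G$ is mixing, so
\[
I(g)=\int_{\Gamma\backslash G}\varphi(z)\varphi(zg)\,dz=\sum_{\gamma\in\Gamma}\vol\{h\in D_0:\gamma^{-1}hg\in D_0\}
\]
has a positive limit as $g\to\infty$. Hence $\int_{D_a}I\gg e^{2\rho(a)}$. Each $\gamma$ contributes at most $(\vol D_0)^2$ to this integral. It contributes nothing unless $\gamma\in D_0D_aD_0^{-1}$, and in that case $\|\kappa(\gamma)-a\|\leq3$.
\end{proof}

\section{Applications to word length}
\label{length}

Let $\Gamma<G$ be discrete and Zariski dense, and let $\GG$ be a free $\Gamma$-graph. Choose an equivariant map $x\mapsto\bar x$ from the vertices to $\Gamma$, with $\bar x_*=1$, and put
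\[
g(x,y)=\bar x^{-1}\bar y.
\]
Then $g(x,y)g(y,z)=g(x,z)$, $g(\gamma x,\gamma y)=g(x,y)$, and $g(x_*,\gamma x_*)=\gamma$. Since there are finitely many orbits, $|g(x,y)|=d(x,y)+O(1)$.

The numbers $M_n=\max\{\|\kappa(g(x,y))\|:d(x,y)\leq n\}$ form a subadditive sequence.

\begin{definition}
The \emph{maximal speed} of $\GG$ is $c=\lim M_n/n=\inf M_n/n$.
\end{definition}

For a Cayley graph, $c$ is the radius of the joint spectrum \cite{BS} of the symmetric generating set.

\begin{lemma}
\label{speed}
We have $c>0$, and there is a constant $C_1$ such that for all vertices $x,y$,
\[
\|\kappa(g(x,y))\|\leq c\,d(x,y)+C_1.
\]
\end{lemma}

\begin{proof}
Since $\|\kappa(\gamma^n)\|\leq M_{n|\gamma|}$, we have $\|\lambda(\gamma)\|\leq c|\gamma|$. Fact \ref{ams} then gives $\|\kappa(\gamma)\|\leq c|\gamma|+O(1)$. This is the stated bound. It forces $c>0$, because $\kappa$ is unbounded on $\Gamma$.
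\end{proof}

The proof of the next theorem uses Theorem \ref{walkthm}, which is proved later and independently.

\begin{theorem}
\label{lengththm}
Let $\Gamma<G$ be an irreducible lattice, uniform or not, and let $\GG$ be a free $\Gamma$-graph. There are $L>1$ and sequences $\gamma_i,\gamma_i'\in\Gamma$, with $|\gamma_i|\to\infty$, such that
\[
\|\kappa(\gamma_i')-\kappa(\gamma_i)\|\leq3\qquad\text{and}\qquad|\gamma_i'|\geq L|\gamma_i|.
\]
\end{theorem}

\begin{proof}
Let $\gamma_i$ be an element $g(x,y)$ at which the maximum $M_i$ is attained, and put $T_i=\|\kappa(\gamma_i)\|\geq ci$. Then $|\gamma_i|\to\infty$ and
\begin{equation}
\label{short}
|\gamma_i|\leq T_i/c+O(1).
\end{equation}
Pass to a subsequence along which $\kappa(\gamma_i)/T_i$ tends to a unit vector $v\in\aaa^+$, and put $\omega=2c\rho(v)>0$. By Lemma \ref{countlemma}, the set
\[
\Sigma_i=\{\gamma\in\Gamma:\|\kappa(\gamma)-\kappa(\gamma_i)\|\leq3\}
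\]
has at least $e^{(\omega-o(1))T_i/c}$ elements.

Theorem \ref{walkthm} provides a positive $\delta<\min(c,\omega)$ such that, for large $n$, at most $e^{(\omega-\delta)n}$ elements satisfy both $|\gamma|=n$ and $\langle v,\kappa(\gamma)\rangle\geq(c-\delta)n$. Choose $\epsilon>0$ with
\[
(1+\epsilon)(c-\delta)<c,\qquad(1+\epsilon)(\omega-\delta)<\omega.
\]
If $i$ is large, $\gamma\in\Sigma_i$, and $|\gamma|\leq(1+\epsilon)T_i/c$, then
\[
\langle v,\kappa(\gamma)\rangle=(1+o(1))T_i\geq(c-\delta)|\gamma|.
\]
So the number of such $\gamma$ is $O(e^{(\omega-\delta)(1+\epsilon)T_i/c})$, which is eventually smaller than $\#\Sigma_i$. Therefore some $\gamma_i'\in\Sigma_i$ has $|\gamma_i'|>(1+\epsilon)T_i/c$. By \eqref{short} we may take $L=1+\epsilon/2$, after discarding finitely many $i$.
\end{proof}

\begin{corollary}
For no word metric on an irreducible lattice $\Gamma<G$ is there a $G$-invariant Riemannian or Finsler metric $d'$ on $X$ such that $|\gamma|/d'(o,\gamma o)\to1$ as $\gamma\to\infty$.
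\end{corollary}

\begin{proof}
By invariance, $d'(o,\gamma_i'o)-d'(o,\gamma_io)$ is bounded.
\end{proof}

\begin{example}
Fix any finite generating set of $\SL(n,\mathbb Z)$, and apply the theorem modulo the center. We obtain arbitrarily large pairs of integer matrices whose corresponding singular values agree up to bounded factors, but whose word lengths differ by a factor of at least $L>1$.
\end{example}

\begin{remark}
The analogous statement over a non-archimedean field is false. The lattices of \cite{CMSZ} have a Cayley graph which is the $1$-skeleton of the building, so that word length is a function of the Cartan projection. Our argument uses the real field in the Appendix, where we differentiate.
\end{remark}

\section{Quasi-isometries of symmetric spaces}
\label{qi}

In this section and the next, none of the irreducible factors $X_1,\dotsc,X_k$ of $X$ is homothetic to $\mathbb H^2$. We quote three results.

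\begin{fact}[See \cite{KL2}]
\label{qigroups}
A finitely generated group quasi-isometric to $X$ has a subgroup of finite index which maps, with finite kernel, onto a uniform lattice in $G$.
\end{fact}

\begin{fact}[Kleiner--Leeb \cite{KL1}]
\label{qisplit}
Every quasi-isometry of $X$ is at bounded distance from a map $\iota\circ(f_1\times\dots\times f_k)$. Here $\iota$ permutes the factors by homotheties, and so normalizes $G$. Each $f_j$ is a quasi-isometry of $X_j$, and is the identity if $X_j$ has rank at least two.
\end{fact}

\begin{fact}[Mostow \cite{Mostow}, Pansu \cite{Pansu}]
\label{pansu}
Let $X\neq\mathbb H^2$ have rank one, and identify $\partial X$ with $N\cup\{\infty\}$, so that $A$ acts on $N$ by dilations. If the boundary map of a quasi-isometry fixes $\infty$, then it is differentiable in the sense of Pansu at almost every point of $N$, with differential an automorphism of $N$ commuting with the dilations.
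\end{fact}

In any rank, an automorphism $\psi$ of $N$ which commutes with conjugation by $A$ defines a map of $X$ by
\[
F_\psi(nao)=\psi(n)ao,\qquad n\in N,\ a\in A.
\]
This map comes from an automorphism of the Lie group $NA$, so it is bi-Lipschitz. It satisfies $F_\psi\circ n=\psi(n)\circ F_\psi$ for $n\in N$.

\begin{lemma}
\label{zoom}
Let $f$ be a quasi-isometry of $X$, and let $\iota$ be as in Fact \ref{qisplit}. There are an automorphism $\psi$ as above, sequences $g_t,g_t'\in G$, and a constant $D$ such that
\[
\limsup_{t\to\infty}d_X\bigl(g_t'\iota^{-1}fg_t(p),F_\psi(p)\bigr)\leq D\qquad\text{for all }p\in X.
\]
\end{lemma}

\begin{proof}
By Fact \ref{qisplit} we may treat each factor separately, and only those of rank one need attention. Composing on both sides with elements of $G$, we may assume that $\partial f$ fixes $\infty$ and $1\in N$, and has differential $\psi$ at $1$. This means that, for $a_t\in A$ contracting $N$ towards $1$, the boundary maps of $f_t=a_t^{-1}fa_t$ converge to $\psi$. The boundary map of $F_\psi$ is also $\psi$.

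Each $p\in X$ lies within a uniform distance of all three sides of some ideal triangle $\Delta$ with a vertex at $\infty$. The maps $f_t$ have common quasi-isometry constants. By the Morse lemma, $f_t(p)$ is uniformly close to the three sides of the triangle $\partial f_t(\Delta)$, and $F_\psi(p)$ to those of $\psi(\Delta)$. The former triangles converge to the latter. Finally, the points within a given distance of all three sides of an ideal triangle form a set of uniformly bounded diameter.
\end{proof}

\section{Applications to commensurability}
\label{comm}

Two results from homogeneous dynamics are needed.

\begin{theorem}[M.~Ratner \cite{Ratner}]
\label{ratner}
Let $\Delta$ be a lattice in a connected Lie group, and let $U$ be a connected $\operatorname{Ad}$-unipotent subgroup. Then $\overline{\Delta U}=\Delta H$ for a closed connected subgroup $H\supset U$ in which $H\cap\Delta$ is a lattice.
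\end{theorem}

\begin{theorem}[W.~Veech \cite{Veech}]
\label{veech}
If $\Gamma<G$ is a uniform lattice, then every orbit of $N$ in $\Gamma\backslash G$ is dense.
\end{theorem}

We can now answer the question of the Introduction.

\begin{theorem}
\label{mainthm}
Suppose that $X$ has no factor $\mathbb H^2$. Let $\Gamma<G$ be a uniform lattice, and let $\GG$ be a $\Gamma$-graph. There is an $L=L(\Gamma,\GG)>1$ with the following property. Let $\Lambda$ be any group and $\GG'$ any $\Lambda$-graph, and suppose that some quasi-isometry $\GG\to\GG'$ has distortion less than $L$. Then a subgroup of finite index in $\Lambda$ maps, with finite kernel, onto a subgroup of finite index in $\Gamma$.
\end{theorem}

\begin{corollary}
Let two finitely generated groups be quasi-isometric to $X$. If they have asymptotically isometric Cayley graphs, for some finite generating sets, then they are isomorphic up to finite index and finite kernels. In particular, two closed hyperbolic manifolds of dimension at least three, whose fundamental groups have asymptotically isometric Cayley graphs, have a common finite cover.
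\end{corollary}

\begin{proof}
Apply to the first group the reduction in the second paragraph of the proof below, and then use the theorem. The last statement follows by Mostow rigidity.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion free and that $\Gamma=\Gamma^1\times\dots\times\Gamma^r$, where $G=G^1\times\dots\times G^r$ and $\Gamma^j$ is an irreducible lattice in $G^j$. The quotient of $\GG$ by $\prod_{i\neq j}\Gamma^i$ is a free $\Gamma^j$-graph, with length function
\[
|\gamma|_j=\min\Bigl\{|\gamma\gamma''|:\gamma''\in\prod_{i\neq j}\Gamma^i\Bigr\}.
\]
Let $L$ be the least of the $r$ constants which Theorem \ref{lengththm} gives for these graphs.

Suppose that $f:\GG\to\GG'$ has distortion at most $L'<L$. By Fact \ref{qigroups} and Selberg's lemma, a subgroup of finite index in $\Lambda$ maps onto a torsion-free uniform lattice in $G$, with finite kernel. The kernel is normal in that subgroup, so its orbits in $\GG'$ have bounded diameter. Dividing $\GG'$ by it therefore changes distances by a bounded amount. So we may assume that $\Lambda$ is itself a torsion-free uniform lattice in $G$.

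We transfer both metrics to $X$. Choose a bounded set containing $o$ which meets each $\Gamma$-orbit exactly once, and put $d_1(\gamma p,\gamma'q)=|\gamma^{-1}\gamma'|$ for $p,q$ in that set. This defines a $\Gamma$-invariant pseudometric, quasi-isometric to $d_X$. Define $d_2$ in the same way from $\Lambda$. Then $f$ becomes a quasi-isometry of $X$ which satisfies
\begin{equation}
\label{adm}
s\,d_1(p,q)-C\leq d_2(fp,fq)\leq L's\,d_1(p,q)+C.
\end{equation}
We keep $s$ and $L'$ fixed, and call a map \emph{$C$-admissible} if it satisfies \eqref{adm}. The following properties are immediate.
\begin{enumerate}
\item[(i)] If $f$ is $C$-admissible, so is $\lambda f\gamma$ for all $\gamma\in\Gamma$ and $\lambda\in\Lambda$.
\item[(ii)] If the maps $f_t$ are $C$-admissible and $\limsup_td_X(f_tp,Fp)\leq D$ for every $p$, then $F$ is $C'$-admissible, where $C'$ depends only on $C$, $D$ and $d_2$.
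\end{enumerate}

\subsubsection*{An algebraic admissible map}
Apply Lemma \ref{zoom}. Replacing $f$, $\Lambda$, $d_2$ by $\iota^{-1}f$, $\iota^{-1}\Lambda\iota$, $\iota^*d_2$, we may assume that $\iota$ is the identity. Both lattices are uniform, so along a subsequence we can write $g_t=\gamma_tb_t$ and $g_t'=b_t'\lambda_t$, with $\gamma_t\in\Gamma$, $\lambda_t\in\Lambda$, $b_t\to b$ and $b_t'\to b'$. By (i), the maps
\[
\lambda_tf\gamma_t=(b_t')^{-1}(g_t'fg_t)b_t^{-1}
\]
are $C$-admissible. The maps $g_t'fg_t$ have common quasi-isometry constants, so (ii) shows that
\[
F=(b')^{-1}F_\psi b^{-1}
\]
is admissible for some constant. Consider the connected unipotent subgroup
\[
U=\{(bnb^{-1},(b')^{-1}\psi(n)b'):n\in N\}<G\times G.
\]
For $(u_1,u_2)\in U$ we have $u_2Fu_1^{-1}=F$. Let $Z$ be the closure of $(\Gamma\times\Lambda)U$. By (i), (ii) and the continuity of $F$, there is a single constant $C'$ such that
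\begin{equation}
\label{hull}
g_2Fg_1^{-1}\text{ is $C'$-admissible for all }(g_1,g_2)\in Z.
\end{equation}

By Theorem \ref{ratner}, $Z=(\Gamma\times\Lambda)H$, where $H\cap(\Gamma\times\Lambda)$ is a lattice in $H$. The image of $Z$ in $\Gamma\backslash G$ is compact and invariant under $bNb^{-1}$, so it is everything, by Theorem \ref{veech}. Thus countably many translates of the first projection of $H$ cover $G$, and that projection must equal $G$. The same holds for the second projection. In terms of Lie algebras, it follows that $\mathfrak h\cap(\mathfrak g\oplus0)$ is an ideal of $\mathfrak g$. There are two cases.

\subsubsection*{The ideal is zero}
Then $\mathfrak h$ is the graph of an automorphism of $\mathfrak g$, and $H$ is the graph of an automorphism of $G$. The lattice $H\cap(\Gamma\times\Lambda)$ projects isomorphically onto lattices contained in $\Gamma$ and in $\Lambda$. These have finite index, which is the conclusion of the theorem.

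\subsubsection*{The ideal is not zero}
Then $H$ contains $G_0\times\{1\}$ for a simple factor $G_0$ of $G$, say $G_0\subset G^1$. By irreducibility, $\Gamma^1G_0$ is dense in $G^1$, so $Z\supset G^1\times\{1\}$. By \eqref{hull}, both $F$ and $Fg$ are $C'$-admissible for $g\in G^1$. The lower bound for $F$ and the upper bound for $Fg$ give
\begin{equation}
\label{almostinv}
d_1(gp,gq)\leq L'd_1(p,q)+2C'/s,\qquad g\in G^1.
\end{equation}

Let $\gamma_i,\gamma_i'\in\Gamma^1$ be given by Theorem \ref{lengththm}, and choose $\gamma_i''\in\prod_{j>1}\Gamma^j$ with $|\gamma_i\gamma_i''|=|\gamma_i|_1$. Comparing Cartan decompositions, we find $k_i\in K\cap G^1$ with $d_X(k_i\gamma_io,\gamma_i'o)\leq3$. Since $\gamma_i''$ commutes with $G^1$, the points $k_i\gamma_i\gamma_i''o$ and $\gamma_i'\gamma_i''o$ are also within distance $3$. So \eqref{almostinv} gives
\[
L|\gamma_i|_1\leq|\gamma_i'|_1\leq|\gamma_i'\gamma_i''|\leq d_1(k_io,k_i\gamma_i\gamma_i''o)+O(1)\leq L'|\gamma_i|_1+O(1).
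\]
This is impossible for large $i$, so the second case does not occur. \qed

\begin{example}
\label{sharp}
The constant $L$ must depend on the graph. Let $\Gamma$ and $\Lambda$ be any two uniform lattices in $G$, and let their orbits through $o$ be $D$-dense. For $R>2D$, generate each lattice by its elements which move $o$ by at most $R$. Subdividing a geodesic shows that, in both groups,
\[
\frac{d_X(o,\gamma o)}R\leq|\gamma|\leq\frac{d_X(o,\gamma o)}{R-2D}+1.
\]
So the two Cayley graphs are quasi-isometric with distortion at most $(R/(R-2D))^2$. For incommensurable lattices, the infimum of the distortion over all pairs of generating sets is therefore $1$, while for each single pair it is greater than $1$.
\end{example}

\begin{remark}
Factors $\mathbb H^2$ were excluded only because Fact \ref{pansu} fails on the circle. For $X=\mathbb H^2$ itself the conclusion of Theorem \ref{mainthm} holds for a simpler reason: any two cocompact Fuchsian groups have isomorphic subgroups of finite index.
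\end{remark}

\section{Extremal walks on graphs}
\label{walks}

We return to the setting of Section \ref{length}. The space $X$ is again arbitrary, $\Gamma<G$ is discrete and Zariski dense, and $\GG$ is a free $\Gamma$-graph of maximal speed $c$. We may think of a path in $\GG$ as a walk on the finite graph $\Gamma\backslash\GG$, whose edges are labelled by elements of $\Gamma$. Then $g(x,y)$ is the product of the labels along the walk.

Fix a unit vector $v\in\aaa^+$, possibly on a wall, and put
\[
\omega=2c\rho(v).
\]
The part of $G$ where $\kappa$ is close to $cnv$ has volume about $e^{\omega n}$. Walks of length $n$ reach exponentially little of it:

\begin{theorem}
\label{walkthm}
There is a $\delta>0$ such that, for all large $n$,
\[
\#\bigl\{g(x,y):d(x,y)=n,\ \langle v,\kappa(g(x,y))\rangle\geq(c-\delta)n\bigr\}\leq e^{(\omega-\delta)n}.
\]
\end{theorem}

The statement remains true if $\delta$ is decreased. To prove it, we write $\langle v,\kappa\rangle$ in terms of matrix norms (Section \ref{linalg}). We then study infinite walks which lose no speed at all. If two of them meet, exchanging their tails cannot produce a faster walk. This puts their endpoints in a thin set, and a compactness argument transfers the resulting bound to finite walks (Section \ref{proof}).

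\section{Some linear algebra}
\label{linalg}

\begin{fact}[Tits \cite{Tits}; see \cite{BQ}]
For each simple restricted root $\alpha$ there is an irreducible real representation $V_\alpha$ of $G$ with the following properties. Its highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and the highest weight space is a line. Every other weight is $\chi_\alpha-\alpha$ minus a nonnegative combination of simple roots. There is an inner product on $V_\alpha$ for which $K$ is orthogonal and $A$ is symmetric.
\end{fact}

In particular, the operator norm of $g$ on $V_\alpha$ is $\|g\|_\alpha=e^{\chi_\alpha(\kappa(g))}$. Let $\theta$ be the set of simple roots with $\alpha(v)>0$. Then
\[
\langle v,\cdot\rangle=\sum_{\alpha\in\theta}\nu_\alpha\chi_\alpha,\qquad\nu_\alpha>0.
\]

Let $e_\alpha$ be a unit highest weight vector, and put $e_\alpha^*=\langle e_\alpha,\cdot\rangle$. Let $Y$ and $Y^*$ be the $G$-orbits of
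\[
\xi_\circ=([e_\alpha])\in\prod_{\alpha\in\theta}\mathbb P(V_\alpha),\qquad\eta_\circ=([e_\alpha^*])\in\prod_{\alpha\in\theta}\mathbb P(V_\alpha^*).
\]
These are flag manifolds, on which $K$ acts transitively. We give them $K$-invariant Riemannian metrics and probability measures. For $\xi\in Y$ and $\eta\in Y^*$, let $\xi_\alpha$ and $\eta_\alpha$ be unit representatives of the components, and define
\[
\beta(g,\xi)=\sum_{\alpha\in\theta}\nu_\alpha\log\|g\xi_\alpha\|,\qquad
B(\eta,\xi)=\sum_{\alpha\in\theta}\nu_\alpha\log|\eta_\alpha(\xi_\alpha)|\in[-\infty,0].
\]
Then
\begin{equation}
\label{cocycle}
\beta(gh,\xi)=\beta(g,h\xi)+\beta(h,\xi),\qquad\max_{\xi\in Y}\beta(g,\xi)=\langle v,\kappa(g)\rangle.
\end{equation}
For $g=k\exp(\kappa(g))l$, the maximum is attained at $l^{-1}\xi_\circ$.

Put $\gap(g)=\min_{\alpha\in\theta}\alpha(\kappa(g))$. When this is positive, the points $\xi_g=k\xi_\circ$ and $\eta_g=l^{-1}\eta_\circ$ depend only on $g$, since their components are its top singular directions. With a suitable choice of signs we have, on $V_\alpha$,
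\begin{equation}
\label{rankone}
g/\|g\|_\alpha=(\xi_g)_\alpha\otimes(\eta_g)_\alpha+O(e^{-\gap(g)}).
\end{equation}

\begin{lemma}
\label{prox}
The following hold for elements with sufficiently large gap.
\begin{enumerate}
\item[(a)] If $\beta(g,\zeta)\geq\langle v,\kappa(g)\rangle-D$, then $\dist(g\zeta,\xi_g)=O_D(e^{-\gap(g)})$.
\item[(b)] For $h$ in a fixed compact set, $\dist(\xi_{gh},\xi_g)$ and $\dist(\eta_{hg},\eta_g)$ are $O(e^{-\gap(g)})$.
\item[(c)] If $\gap(g_n)\to\infty$ and $\eta_{g_n}\to\eta$, then for every $\zeta\in Y$,
\[
\beta(g_n,\zeta)-\langle v,\kappa(g_n)\rangle\to B(\eta,\zeta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $\beta(g,\zeta)-\langle v,\kappa(g)\rangle$ is the sum of the nonpositive terms $\nu_\alpha\log(\|g\zeta_\alpha\|/\|g\|_\alpha)$. Under the hypothesis of (a), each term is at least $-D$. So (a) and (c) both follow from \eqref{rankone}.

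For (b), write $\xi_{gh}=gh\zeta$ with $\beta(gh,\zeta)=\langle v,\kappa(gh)\rangle$. By \eqref{cocycle} and Fact \ref{cartan}, $\beta(g,h\zeta)\geq\langle v,\kappa(g)\rangle-O(1)$, so (a) applies to $h\zeta$. The statement about $\eta$ follows by taking transposes.
\end{proof}

\begin{definition}
A set $\mathcal M\subset Y^*\times Y$ is \emph{monotone} if $B$ is bounded below on $\mathcal M$ and, for all $(\eta,\xi)$ and $(\eta',\xi')$ in $\mathcal M$,
\[
B(\eta,\xi)+B(\eta',\xi')\geq B(\eta,\xi')+B(\eta',\xi).
\]
\end{definition}

We show in the Appendix that the $\epsilon$-neighborhood of a monotone set has measure $O(\epsilon)$.

\section{Proof of Theorem \ref{walkthm}}
\label{proof}

\subsection{A Barabanov function}
For a vertex $x$ and $\xi\in Y$, put
\[
u(x,\xi)=\sup_y\bigl(\beta(g(y,x),\xi)-c\,d(y,x)\bigr).
\]
By Lemma \ref{speed} and \eqref{cocycle}, $0\leq u\leq C_1$. The function $u(x,\cdot)$ depends only on the $\Gamma$-orbit of $x$, so there are finitely many such functions.

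Each of them is continuous. Indeed, $e^{u(x,\cdot)}$ is a supremum of functions of the form $t\prod_\alpha(\|g\xi_\alpha\|/\|g\|_\alpha)^{\nu_\alpha}$ with $0<t\leq e^{C_1}$, and these are equicontinuous in $\xi$.

The cocycle identity and the triangle inequality give
\begin{equation}
\label{sub}
u(x,\xi)\geq\beta(g(y,x),\xi)-c\,d(y,x)+u(y,g(y,x)\xi).
\end{equation}

A \emph{decorated walk} is a sequence $(x_i,\xi_i)$, where consecutive $x_i$ are adjacent vertices, $\xi_i\in Y$, and $\xi_i=g(x_i,x_{i+1})\xi_{i+1}$. Write $g_{i,j}=g(x_i,x_j)$ and $u_i=u(x_i,\xi_i)$. The \emph{defect} of the $i$th step is
\[
c+u_{i+1}-u_i-\beta(g_{i,i+1},\xi_{i+1}).
\]
It is nonnegative, by \eqref{sub}. The defects of the steps between times $i$ and $j$ add up to
\begin{equation}
\label{total}
c(j-i)+u_j-u_i-\beta(g_{i,j},\xi_j).
\end{equation}
A decorated walk is \emph{tight} if it is indexed by all of $\mathbb Z$ and all its defects vanish.

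\subsection{The endpoints of tight walks}
Consider a tight walk, and let $n=j-i>0$. By \eqref{total} and Lemma \ref{speed},
\begin{equation}
\label{squeeze}
cn-C_1\leq\beta(g_{i,j},\xi_j)\leq\langle v,\kappa(g_{i,j})\rangle\leq\|\kappa(g_{i,j})\|\leq cn+C_1.
\end{equation}
Expanding the square, we get $\|\kappa(g_{i,j})-cnv\|^2\leq4cC_1n+C_1^2$. Thus
\begin{equation}
\label{straight}
\kappa(g_{i,j})=cnv+O(\sqrt n).
\end{equation}
Here and below, implied constants do not depend on the walk. Put
\[
\tau=\frac c2\min_{\alpha\in\theta}\alpha(v),
\]
so that $0<\tau<\omega$. By \eqref{straight}, $\gap(g_{i,j})\geq\tau n$ for large $n$.

The element $g_{-n-1,0}$ is obtained from $g_{-n,0}$ by multiplying on the left by one of finitely many elements. By Lemma \ref{prox}(b), the points $\eta_{g_{-n,0}}$ converge geometrically to some $\eta\in Y^*$. Since $\xi_0=g_{0,n}\xi_n$, we can also apply Lemma \ref{prox}(a), using \eqref{squeeze}. Altogether,
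\begin{equation}
\label{ends}
\dist(\eta_{g_{-n,0}},\eta)+\dist(\xi_{g_{0,n}},\xi_0)=O(e^{-\tau n}).
\end{equation}

For a vertex $x$, let $\mathcal M_x$ be the set of pairs $(\eta,\xi_0)$ arising from tight walks with $x_0=x$.

\begin{lemma}
\label{monolemma}
The set $\mathcal M_x$ is monotone.
\end{lemma}

\begin{proof}
Fix a tight walk with $x_0=x$, and write $g_n=g_{-n,0}$. By \eqref{squeeze} and Lemma \ref{prox}(c), $B(\eta,\xi_0)\geq-2C_1$. We claim that for all $\zeta\in Y$,
\begin{equation}
\label{support}
u(x,\zeta)-u(x,\xi_0)\geq B(\eta,\zeta)-B(\eta,\xi_0).
\end{equation}
We may assume that $B(\eta,\zeta)$ is finite. By \eqref{sub},
\[
u(x,\zeta)\geq\beta(g_n,\zeta)-cn+u(x_{-n},g_n\zeta),
\]
and by tightness equality holds when $\zeta=\xi_0$. Subtracting,
\[
u(x,\zeta)-u(x,\xi_0)\geq\bigl[\beta(g_n,\zeta)-\beta(g_n,\xi_0)\bigr]+\bigl[u(x_{-n},g_n\zeta)-u(x_{-n},g_n\xi_0)\bigr].
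\]
By Lemma \ref{prox}(c), the first bracket tends to the right side of \eqref{support}. By (c) and then (a), the distances from $g_n\zeta$ and from $g_n\xi_0$ to $\xi_{g_n}$ both tend to zero. The finitely many functions $u(y,\cdot)$ are uniformly continuous, so the second bracket tends to zero. This proves \eqref{support}.

Now take $(\eta,\xi)$ and $(\eta',\xi')$ in $\mathcal M_x$. Apply \eqref{support} to the first pair with $\zeta=\xi'$, and to the second with $\zeta=\xi$. Adding the two inequalities gives the result.
\end{proof}

\subsection{Counting tight walks}
Let $P_m\subset\Gamma$ be the set of elements $g_{0,m}$ arising from tight walks.

\begin{lemma}
\label{tightcount}
For all sufficiently large even $m$, we have $\#P_m\leq e^{(\omega-\tau/3)m}$.
\end{lemma}

\begin{proof}
Let $m=2n$. Shifting time, it is enough to count the pairs $(g^-,g^+)=(g_{-n,0},g_{0,n})$. There are finitely many orbits of vertices, so we may fix $x_0=x$.

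Since $\Gamma$ is discrete, there is a compact neighborhood $W$ of $1$ in $G$ such that the sets $Wg^-\times g^+W$ are disjoint for distinct pairs. They all have the same positive volume. By \eqref{straight}, \eqref{ends} and Lemma \ref{prox}(b), every point $(h^-,h^+)$ of such a set satisfies
\[
\kappa(h^\pm)=cnv+O(\sqrt n),\qquad\dist\bigl((\eta_{h^-},\xi_{h^+}),\mathcal M_x\bigr)=O(e^{-\tau n}).
\]
We estimate the volume of the region so defined by Fact \ref{cartan}. Each of the two integrals over $\aaa^+$ is at most $e^{\omega n+O(\sqrt n)}$. The integral over the compact factors is the measure of an $O(e^{-\tau n})$-neighborhood of $\mathcal M_x$. By Lemma \ref{monolemma} and Theorem \ref{thin}, this is $O(e^{-\tau n})$. Hence
\[
\#P_m\leq e^{2\omega n-\tau n+O(\sqrt n)}=e^{(\omega-\tau/2)m+O(\sqrt m)}.\qedhere
\]
\end{proof}

\subsection{Walks which are nearly tight}
Fix $m$ as in Lemma \ref{tightcount}.

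\begin{lemma}
\label{compact}
There is an integer $R\geq1$ with the following property. If a decorated walk indexed by $-R\leq i\leq m+R$ has all defects at most $1/R$, then $g_{0,m}\in P_m$.
\end{lemma}

\begin{proof}
Otherwise, take a counterexample for each $R$. Translating the vertices by $\Gamma$ changes neither the defects nor the $g_{i,j}$, so we may assume that $x_0$ lies in a fixed finite set. The graph is locally finite, $Y$ is compact, and $u$ is continuous. A diagonal subsequence therefore converges to a tight walk. Far along this subsequence, $g_{0,m}$ equals its value for the limit, and so lies in $P_m$. This is a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{walkthm}. Let $x_0,\dotsc,x_n$ be a geodesic in $\GG$ with $\langle v,\kappa(g_{0,n})\rangle\geq(c-\delta)n$. Decorate it by choosing $\xi_n$ to maximize $\beta(g_{0,n},\cdot)$. By \eqref{cocycle} and \eqref{total}, its defects add up to at most $\delta n+C_1$. So at most $R(\delta n+C_1)$ of them exceed $1/R$.

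Cut the walk into $q=\lfloor n/m\rfloor$ blocks of length $m$ and a remainder. Call the $j$th block \emph{bad} if $g_{(j-1)m,jm}\notin P_m$. By Lemma \ref{compact}, a bad block is within $R$ steps either of an end of the walk or of a step with defect greater than $1/R$. So the number of bad blocks is at most
\[
(2R+2)\bigl(R(\delta n+C_1)+2\bigr).
\]
Given $\epsilon>0$, this is at most $\epsilon q$, provided that $\delta$ is small and $n$ is large.

Let $Q$ be the number of values of $g(x,y)$ with $d(x,y)\leq m$. The element $g_{0,n}$ is the product of the elements attached to the blocks and to the remainder. The number of its possible values is therefore at most
\[
Q\,e^{(\omega-\tau/3)mq}\sum_{j\leq\epsilon q}\binom qjQ^j.
\]
If $\epsilon$ is small enough, this is at most $e^{(\omega-\tau/4)n}$ for all large $n$. We fix such an $\epsilon$, and then choose a corresponding $\delta\leq\tau/4$. \qed

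\appendix

\section{Monotone sets and Minty's argument}

We keep the notation of Section \ref{linalg}. Let $\Omega\subset Y^*\times Y$ be the open set where $B$ is finite. On $\Omega$ the function $B$ is smooth, and its mixed second derivative $\partial_\eta\partial_\xi B$ is a well-defined bilinear form on $T_\eta Y^*\times T_\xi Y$.

\begin{lemma}
\label{twist}
The form $\partial_\eta\partial_\xi B$ is nonzero at every point of $\Omega$.
\end{lemma}

\begin{proof}
First, $\Omega$ is a single $G$-orbit. Indeed, suppose that $(\eta_\circ,\xi)\in\Omega$. By the Bruhat decomposition, $\xi=\bar nw\xi_\circ$, where $w$ represents an element of the Weyl group and $\bar n$ lies in the unipotent group opposite to $N$. That group fixes each $e_\alpha^*$, so $e_\alpha^*(we_\alpha)\neq0$ for all $\alpha\in\theta$. Since $we_\alpha$ is a weight vector, it must be proportional to $e_\alpha$. Thus $(\eta_\circ,\xi)=\bar n(\eta_\circ,\xi_\circ)$.

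Next, $B(g\eta,g\xi)-B(\eta,\xi)$ is the sum of a function of $\eta$ and a function of $\xi$. So the mixed derivative is $G$-invariant, and it suffices to examine it at $(\eta_\circ,\xi_\circ)$.

Take $\alpha_0\in\theta$ and a nonzero vector $E$ in the root space of $-\alpha_0$. Consider the curves in $Y$ and $Y^*$ with components $\exp(tE)e_\alpha$ and $\langle\exp(sE)e_\alpha,\cdot\rangle$. The second lies in $Y^*$ because $G$ is closed under transposition. Distinct weight spaces are orthogonal, so
\[
\langle\exp(sE)e_\alpha,\exp(tE)e_\alpha\rangle=1+st\|Ee_\alpha\|^2+O(s^2t^2).
\]
Normalizing the vectors only adds functions of one variable to $B$. Hence $\partial_s\partial_tB=\sum_\alpha\nu_\alpha\|Ee_\alpha\|^2$ at $s=t=0$. Finally, $\|Ee_{\alpha_0}\|^2=\chi_{\alpha_0}([E^{T},E])$. This is not zero, because $[E^{T},E]$ is a nonzero multiple of the vector in $\aaa$ dual to $\alpha_0$.
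\end{proof}

\begin{theorem}[Compare \cite{Minty,MPW}]
\label{thin}
If $\mathcal M\subset Y^*\times Y$ is monotone, then its $\epsilon$-neighborhood has measure $O(\epsilon)$ as $\epsilon\to0$.
\end{theorem}

\begin{proof}
The set $\mathcal M$ lies in a compact subset of $\Omega$, so we may work near one point of $\Omega$. Take coordinates $y$ on $Y^*$ and $z$ on $Y$, each ranging over a small ball. Let $b_{y,z}$ denote the mixed derivative in these coordinates. Then
\begin{multline*}
B(y,z)+B(y',z')-B(y,z')-B(y',z)\\
=\int_0^1\!\!\int_0^1b_{y'+s(y-y'),\,z'+t(z-z')}(y-y',z-z')\,ds\,dt.
\end{multline*}
By Lemma \ref{twist}, there is a vector $w=(w_1,w_2)$ with $b(w_1,w_2)<0$ at the center. After shrinking the balls, the integrand is negative whenever $(y-y',z-z')$ is a nonzero vector in a fixed narrow double cone about $\mathbb Rw$.

By monotonicity, no difference of two points of $\mathcal M$ in this chart is such a vector. So this part of $\mathcal M$ is the graph of a Lipschitz function on a bounded subset of the hyperplane $w^\perp$. Its $\epsilon$-neighborhood meets each line parallel to $w$ in a set of length $O(\epsilon)$, and Fubini's theorem gives the result.
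\end{proof}

\end{document}
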